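# The threshold bias of the Chvátal–Erdős triangle game is $(\sqrt2+o(1))\sqrt n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the $(1:q)$ triangle game, Maker and Breaker alternately claim $1$ and $q$ edges of $K_n$, and Maker wins if she builds a triangle. Chvátal and Erdős showed in 1978 that Maker wins for $q\le\sqrt{2n}-O(1)$. We prove that Breaker wins for $q\ge(\sqrt2+o(1))\sqrt n$. The best previous constant was $\sqrt{8/3}$. The constant $\sqrt2$ was known only for variants in which Breaker may save moves for later rounds.

## 1. Introduction

Maker moves first. Let $q_\triangle(n)$ be the least $q$ for which Breaker wins the $(1:q)$ triangle game on $K_n$.

**Previous results.** Chvátal and Erdős [4] proved that
$$\sqrt{2n-2}-\tfrac32\le q_\triangle(n)\le\lceil2\sqrt n\rceil .$$
Balogh and Samotij [1] lowered the constant in the upper bound to $2-1/24$ and gave evidence that the truth is $\sqrt2$. The best upper bound so far is $(\sqrt{8/3}+o(1))\sqrt n$, due to Glazik and Srivastav [7].

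Lüderssen, Nießen and Rathke [8] recently allowed Breaker to store unused moves in a budget. They proved that the threshold of this game is exactly $\lceil\sqrt{2n-2}-\frac32\rceil$. They also showed that it remains $(\sqrt2+o(1))\sqrt n$ if Breaker may answer at most $q$ threats per round. Their main open question is whether the budget is needed to reach the constant $\sqrt2$. We show that it is not.

**Theorem 1.** *In the original triangle game, with no budget,*
$$q_\triangle(n)=(\sqrt2+o(1))\sqrt n .$$

The theorem has two further consequences.

* In the $a$-budget game of [8], Breaker keeps a fraction $a$ of his unused moves. Its threshold lies between those of the budget game and the original game, so it is $(\sqrt2+o(1))\sqrt n$ for every $a\in[0,1]$. The infimum of such $a$, asked for in [8, Section 5], is therefore $0$.
* Bednarska and Łuczak [3] conjectured that the threshold bias of every $H$-game has a leading constant. This was open for every $H$ containing a cycle (see [7, 10]). Theorem 1 proves it for the triangle.

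The result is asymptotic. We do not determine $q_\triangle(n)$ exactly.

**Outline.** Let $N(v)$ be Maker's neighbourhood of $v$, let $d(v)=|N(v)|$, and let $F(v)$ be the set of vertices joined to $v$ by a free (unclaimed) edge. By claiming $uv$, Maker creates
$$\tau(uv)=|N(v)\cap F(u)|+|N(u)\cap F(v)|$$
*threats*, that is, free edges that would complete a triangle. Take $m$ slightly larger than $\sqrt{2n}$. We show that Breaker can maintain the following property.

> $(\ast)$ If $uv$ is free, then at most $m-d(u)$ of the first $m/2$ Maker-neighbours of $v$ lie in $F(u)$.

This implies $\tau(uv)\le m$, even though Maker's degrees may come close to $m$.

To see why $(\ast)$ should hold, suppose Maker joins $v$ to many vertices of a small set $S$. Whenever such a move creates few threats, Breaker has spare moves, and he uses them to exhaust the edges from $v$ to $S$. So Maker must keep creating many threats. Breaker forces her graph to be random-like, and then the neighbourhoods of the neighbours of $v$ overlap, so the supply of new threats at $v$ decays exponentially. Lemma 7 makes this quantitative, and Lemma 8 shows that the decay is fast enough to prove $(\ast)$ by induction.

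We use exponential weights in the tradition of Erdős–Selfridge [5] and Beck [2]. Spending the spare moves on edges of maximum potential, and the degree count in Lemma 3, come from Glazik and Srivastav [7]. Counting actual threats and claiming dangerous edges in advance is used in [8]. Lemma 5 is a weak regularity lemma in the style of Frieze and Kannan [6], with a non-quadratic energy as in Scott [9].

## 2. Parameters and notation

Fix $0<\varepsilon<1/10$. Put $C=4/\varepsilon$. Choose an even integer $K\ge(C+10)/\varepsilon$ and an integer $R\ge8K/\varepsilon$, and put $\delta=\varepsilon^2/(2K^3R)$. Throughout, $n$ is sufficiently large, and implicit constants may depend on these parameters.

Let $\ell$ be the least positive integer with $n\le(\frac12-\varepsilon)(K\ell)^2$, and put
$$m=K\ell,\qquad h=\lceil\varepsilon m\rceil .$$
Then $\ell,m,h=\Theta(\sqrt n)$ and
$$n\le(\tfrac12-\varepsilon)m^2,\qquad h\ell\ge2\varepsilon n/K. \tag{1}$$

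We give a winning strategy in which Breaker claims at most $m+3h$ edges per round. If the rules require more, he takes arbitrary extra edges and continues to treat them as free. This only restricts Maker.

Write $V=V(K_n)$ and $x_+=\max(x,0)$. Let $N_i(v)$ be the set of the first $\min(i,d(v))$ Maker-neighbours of $v$, in the order in which they were acquired. An *arc* is an ordered pair of distinct vertices, and $T\times S$ denotes the set of arcs from $T$ to $S$.

## 3. Systems of tests

A *test* is a set $X$ of arcs, possibly changing with time. For an edge $e$, let $X(e)\in\{0,1,2\}$ be the number of orientations of $e$ currently in $X$.

A *system* is a family of weighted tests. Each test is started before or during the game, with an initial weight $\mu_X\in(0,1]$. We require that the initial weights of all tests ever started sum to at most $n^3$. The *load* of an edge $e$ is the sum, over the tests started so far, of $X(e)$ times the current weight of $X$.

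Put $\theta=n^{-3/4}$. In round $t$ the system is run as follows.

1. Maker claims a free edge $e_t$, which comes with a *demand* $\sigma_t\in\{0,\dots,m\}$. The weight of each test $X$ is multiplied by $1+\theta\sigma_tX(e_t)$.
2. Tests may be changed, and new tests may be started.
3. Breaker claims $q_t$ edges one at a time, always choosing a free edge $e$ of maximum load. After each choice, the weight of each test $X$ is multiplied by $1-\theta X(e)$.

Breaker may also claim other edges, which do not affect the weights. The game ends when no free edge remains. We use two kinds of system.

* **Type I:** a test never changes once started, and $q_t=\sigma_t+h$.
* **Type II:** tests may change arbitrarily in step 2, and $q_t=\sigma_t=h$.

Let $\mathsf M(X)$ be the sum of $\sigma_tX(e_t)$ over Maker's moves since $X$ was started. Let $\mathsf B(X)$ be the sum of $X(e)$ over the edges claimed in step 3 since then. Each term is evaluated when the edge is claimed. Note that $\mathsf B(X)$ is at most the number of arcs that have ever belonged to $X$.

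**Lemma 2.** *In a system of either type, every test satisfies at all times*
$$\mathsf M(X)\le\big(1+O(n^{-1/4})\big)\mathsf B(X)+O\big(n^{3/4}\log(n/\mu_X)\big).$$

*Proof.* Just before Maker's $t$-th move, let $\Phi_t$ be the total weight and $L_t$ the maximum load of a free edge. Let $\nu_t$ be the total initial weight of the tests started in round $t$.

Suppose round $t+1$ takes place. Loads do not increase during step 3, so every edge chosen in step 3 of round $t$ had load at least $L_{t+1}$. Hence
$$\Phi_{t+1}\le\Phi_t+\nu_t+\theta(\sigma_tL_t-q_tL_{t+1}).$$
For Type II this says
$$\Phi_{t+1}+\theta hL_{t+1}\le\Phi_t+\theta hL_t+\nu_t.$$

For Type I we have $L_{t+1}\le(1+2\theta m)L_t+2\nu_t$, so $(L_{t+1}-L_t)_+\le2\theta mL_{t+1}+2\nu_t$. Since $2\theta m^2\le h$,
$$\begin{aligned}
\sigma_tL_t-q_tL_{t+1}&\le m(L_t-L_{t+1})+m(L_{t+1}-L_t)_+-hL_{t+1}\\
&\le m(L_t-L_{t+1})+2m\nu_t .
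\end{aligned}$$
As $2\theta m\le1$, this gives
$$\Phi_{t+1}+\theta mL_{t+1}\le\Phi_t+\theta mL_t+2\nu_t.$$

Since $L_1\le2\Phi_1$, in both cases $\Phi_t\le2n^3$ for all $t$. In particular, $X$ has weight at most $2n^3$ before each move of Maker. For $0\le x\le\frac12$ we have $\ln(1+x)\ge x(1-x)$ and $\ln(1-x)\ge-x(1+2x)$. Taking logarithms gives
$$\theta(1-2\theta m)\mathsf M(X)-\theta(1+4\theta)\mathsf B(X)\le\ln(2n^3/\mu_X).$$
This proves the claim before each move of Maker. Within a round, $\mathsf M(X)$ grows by at most $2m$, which the error term absorbs. ∎

## 4. Breaker's strategy

We stop the play just before the first move, if any, in which Maker would claim an edge $e$ with $\tau(e)>m$. All statements below concern the play up to and including that position. In Section 8 we show that no such move is ever available.

### Definitions

For a Maker edge $vw$, define the following in the position just before it was claimed:
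$$N_{vw}=N(w),\qquad z_{vw}=d(w),\qquad D_{vw}=N(w)\cap F(v),\qquad b_{vw}=|N(v)\cap F(w)|,$$
and $\sigma_{vw}=m-\tau(vw)\ge0$. Thus
$$m-b_{vw}=\sigma_{vw}+|D_{vw}|. \tag{2}$$

Breaker runs one system of each type. In the Type I system, Maker's edge $vw$ has demand $\sigma_{vw}$. Let $B(v)$ be the set of vertices joined to $v$ by edges that Breaker claimed for the Type I system. For $S\subseteq V$ put
$$\xi(v,S)=\sum_{w\in N(v)\cap S}\sigma_{vw}-|B(v)\cap S| .$$

Let $F_0(v)=V\setminus\{v\}$. For $j\ge1$, let $F_j(v)$ be the set $F(v)$ in the round in which $d(v)$ reaches $j\ell$, just after Breaker has claimed that round's threats. Put $F^*(v)=F_{\lfloor d(v)/\ell\rfloor}(v)$, so that $F(v)\subseteq F^*(v)$.

For a partition $P$ of $V$, a part $A\in P$ and sets $N,F\subseteq V$, put
$$\pi_A(N)=\min\Big\{\frac{|N\cap A|}{|A|},\frac Cm\Big\},\qquad
\operatorname{err}_P(N,F)=\sum_{A\in P}\Big(|N\cap F\cap A|-\pi_A(N)\,|F\cap A|\Big)_+ .$$
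Adding one vertex to $N$ increases $\operatorname{err}_P(N,F)$ by at most $1$. In a given position we use the following terms.

* An arc $(v,w)$ is *$P$-bad* if $\operatorname{err}_P(N(w),F^*(v))>3\ell$.
* $\iota(v,P)$ is the number of $w\in N(v)$ such that $(v,w)$ was $P$-bad just before Maker claimed $vw$.
* $P$ is *regular* if, for every $F\subseteq V$, all but at most $\delta n$ vertices $w$ satisfy $\operatorname{err}_P(N_i(w),F)\le2\ell$ for all $i$.

### Global tests

The following tests are started before the game.

* In both systems, the test $T\times S$ for all $T,S\subseteq V$, each with initial weight $4^{-n}$.
* In the Type II system, for every partition $P$ of $V$, the set of currently $P$-bad arcs, with initial weight $n^{-n}$.

### Certificates and local tests

To *issue a certificate* $(S,P,W)$ for a vertex $u$, Breaker puts $S=F(u)$ and chooses a regular partition $P$ in which $S$ is a union of parts. Such a partition exists by Lemma 5, whose proof uses only the play so far. He then puts
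$$W=\{v:\ \xi(v,S)>m\ell\ \text{ or }\ \iota(v,P)>\ell\}.$$
The triple $(S,P,W)$ stays fixed from then on. For every $v\in V$ he also starts two *local tests* of initial weight $1$:

* in the Type I system, the test $\{v\}\times S$;
* in the Type II system, the set of currently $P$-bad arcs $(v,w)$, $w\in V$.

Before the game, every vertex receives the initial certificate $(V,\{V\},\varnothing)$, with its local tests. The partition $\{V\}$ is trivially regular at that time.

### A round

After Maker claims $e$, Breaker does the following.

1. He claims the $\tau(e)$ threats.
2. He updates the sets $F^*(v)$ and the tests defined by bad arcs. He *visits* the two ends of $e$ and the next $R$ vertices in a fixed cyclic order of $V$, each vertex at most once. He issues a new certificate for every visited vertex whose total number of visits is now a multiple of $\ell$.
3. He claims $m-\tau(e)+h$ edges for the Type I system, and then $h$ edges for the Type II system.
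4. For each visited vertex $u$, with newest certificate $(S,P,W)$, he claims $\lceil h/(2R)\rceil$ free edges from $u$ to $W$, or all of them if fewer remain.

Step 4 uses at most $(R+2)\lceil h/(2R)\rceil\le h$ edges, so Breaker claims at most $m+3h$ edges per round.

There are $O(n^2/h)$ rounds, hence $O(n^{3/2})$ visits and $O(n)$ certificates. The total initial weight in each system is therefore $O(n^2)$, and Lemma 2 applies.

## 5. What the strategy guarantees

The statements of this section hold in the initial position and in every position in which step 1 of the current round has been completed.

For fixed $v$, the sets $F(v)$, $B(v)$ and $D_{vw}$ $(w\in N(v))$ are pairwise disjoint. This is because the edges from $v$ to $D_{vw}$ are claimed in step 1 of the round in which Maker claims $vw$.

**Lemma 3.** *Every vertex $u$ satisfies $d(u)<m$ and*
$$|F(u)|\le n-m\,d(u)+\tfrac12d(u)^2+m\ell .$$

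*Proof.* The Type I local test $\{u\}\times V$ runs from the start with initial weight $1$. Lemma 2 gives $\xi(u,V)\le O(n^{3/4}\log n)\le m\ell$. If $w$ is the $i$-th neighbour of $u$, then $b_{uw}\le i-1$. By (2),
$$n-|F(u)|\ge|B(u)|+\sum_{w\in N(u)}|D_{uw}|\ge\sum_{w\in N(u)}(m-b_{uw})-m\ell\ge m\,d(u)-\tfrac12d(u)^2-m\ell .$$
If $d(u)$ ever reached $m$, then (1) would give $|F(u)|\le(1/K-\varepsilon)m^2<0$. ∎

In particular, $F^*(v)$ takes at most $K$ values during the game.

**Lemma 4.** *For $A\subseteq V$, let $T=\{w:|N(w)\cap A|>C|A|/m\}$. Then $\sum_{w\in T}|N(w)\cap A|=O(n^{5/4})$.*

*Proof.* Call the sum $E$. Then $|T||A|\le mE/C\le hE/4$. Lemma 2 for the Type II test $T\times A$ gives
$$hE\le2|T||A|+O(n^{7/4})\le hE/2+O(n^{7/4}).\qquad∎$$

**Lemma 5.** *For every $S\subseteq V$ there is a regular partition in which $S$ is a union of parts.*

*Proof.* Let $\mathcal N$ be the list of the $Kn$ sets $N_{j\ell}(w)$ with $w\in V$ and $1\le j\le K$. It suffices to find $P$, with $S$ a union of parts, such that
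$$\sum_{N\in\mathcal N}\operatorname{err}_P(N,F)\le\delta n\ell\qquad\text{for all }F\subseteq V. \tag{3}$$
Indeed, all but at most $\delta n$ vertices $w$ then have $\operatorname{err}_P(N_{j\ell}(w),F)\le\ell$ for all $j$, and hence $\operatorname{err}_P(N_i(w),F)\le2\ell$ for all $i$.

Put $\rho(N,A)=m|N\cap A|/|A|$ and
$$\mathcal E(P)=\sum_{N\in\mathcal N}\sum_{A\in P}|A|e^{-\rho(N,A)}\in[0,Kn^2].$$
Start with $\{S,V\setminus S\}$. While some $F$ violates (3), split every part $A$ into $A\cap F$ and $A\setminus F$. Empty parts are always discarded. We show that, as long as $|P|\le n^{1/5}$, each step increases $\mathcal E$ by $\Omega(n^2)$. Since a step at most doubles $|P|$, the process then stops after $O(1)$ steps.

By Lemma 4, the pairs $(N,A)$ with $\rho(N,A)>C$ contribute $O(|P|n^{5/4})=o(n\ell)$ to the left side of (3). Call a pair *useful* if $\rho(N,A)\le C$ and
$$\Delta(N,A):=|N\cap F\cap A|-\frac{|N\cap A||F\cap A|}{|A|}>0 .$$
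The values of $\Delta$ on useful pairs therefore sum to at least $\delta n\ell/2$.

Fix a pair $(N,A)$. Write $\rho=\rho(N,A)$, and $\rho'=\rho(N,A')$ for a piece $A'$ of $A$. As $\sum_{A'}|A'|(\rho'-\rho)=0$, the contribution of the pair to $\mathcal E$ increases by
$$\sum_{A'}|A'|\big(e^{-\rho'}-e^{-\rho}+e^{-\rho}(\rho'-\rho)\big).$$
Every term is nonnegative by convexity. For a useful pair, the piece $A'=A\setminus F$ is nonempty and has $\rho'=\rho-m\Delta/|A'|\in[0,C]$. By Taylor's theorem its term is at least $\frac12e^{-C}m^2\Delta^2/|A|$. By Cauchy–Schwarz, the total increase is at least
$$\tfrac12e^{-C}m^2\,\frac{(\delta n\ell/2)^2}{Kn^2}=\Omega(n^2).\qquad∎$$

**Lemma 6.** *Every certificate $(S,P,W)$ has the following properties.*

(a) $|W|\le h\ell/(2R)$.

(b) *If $v\notin W$, then $\xi(v,S)\le2m\ell$ and $\iota(v,P)\le2\ell$ as long as Maker has made at most $3\ell n/R$ moves since the certificate was issued.*

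*Proof.* (a) Consider the position in which the certificate is issued. Let $T=\{v:\xi(v,S)>m\ell\}$. Lemma 2 for the global Type I test $T\times S$ gives
$$|T|m\ell\le\sum_{v\in T}\xi(v,S)=\mathsf M(T\times S)-\mathsf B(T\times S)\le O(n^{7/4}).$$
So $|T|=o(n)$.

Next, apply the regularity of $P$ to each of the at most $Kn$ sets $F_j(v)$. Every earlier neighbourhood of a vertex $w$ is one of the sets $N_i(w)$. Hence at most $K\delta n^2$ arcs have ever been $P$-bad. The global test for $P$ has been running since the start of the game, so Lemma 2 gives
$$h\sum_v\iota(v,P)\le2K\delta n^2+O(n^{7/4}\log n).$$
By (1) and the choice of $\delta$,
$$|W|\le\frac{2K\delta n^2}{h\ell}+o(n)\le\frac{\varepsilon n}{2KR}+o(n)\le\frac{\varepsilon n}{KR}\le\frac{h\ell}{2R}.$$

(b) By Lemma 2 for the local test $\{v\}\times S$, the quantity $\xi(v,S)$ exceeds its value at the time of issue by at most $O(n^{3/4}\log n)\le m\ell$.

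During the stated period, at most $6n/R$ vertices gain more than $\ell$ Maker edges. Let $w$ be any other vertex, and suppose $(v,w)$ is $P$-bad at some time in the period. Then the neighbourhood $N$ of $w$ at the time of issue satisfies $\operatorname{err}_P(N,F_j(v))>2\ell$ for some $j$. Regularity applies to every set $F$, including sets $F_j(v)$ determined later, so there are at most $K\delta n\le n/R$ such $w$.

Thus at most $7n/R$ arcs belong to the Type II local test of $v$ during the period. By Lemma 2 and (1), $h\,\iota(v,P)$ increases by at most
$$14n/R+o(n)\le2\varepsilon n/K\le h\ell.\qquad∎$$

## 6. The key inequality

**Lemma 7.** *Consider a position just before a move of Maker. Let $uv$ be free with $d(u)>0$, and let $T\subseteq N(v)\cap F(u)$. Put*
$$r=1-\frac{d(u)}m,\qquad G=\frac{1-r^2}2,\qquad Y=\frac1{m^2}\sum_{w\in T}(m-b_{vw}),\qquad Z=\frac1{m^2}\sum_{w\in T}z_{vw}.$$
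*Then $Y+Ge^{-Z/G}\le\frac12$.*

*Proof.* **Choosing a certificate.** Let $(S,P,W)$ be the second newest certificate of $u$, or the initial one if $u$ has only one.

If this is the initial certificate, then $W=\varnothing$. Otherwise it was the newest certificate during $\ell$ visits to $u$. By Lemma 6(a) and step 4, no free edge from $u$ to $W$ remains. In either case $v\notin W$.

Since the certificate was issued, $u$ has had fewer than $2\ell$ further visits. It is visited at least once in any $\lceil n/R\rceil$ consecutive rounds, so at most $3\ell n/R$ rounds have passed, and Lemma 6(b) applies to $v$.

Also, $d(u)$ has grown by less than $2\ell$ since the issue. As $Gm^2=m\,d(u)-\frac12d(u)^2$, Lemma 3 at the time of issue gives
$$n':=n-|S|\ge Gm^2-3m\ell. \tag{4}$$
For the initial certificate, (4) follows directly from $d(u)<2\ell$. Note also that $T\subseteq F(u)\subseteq S$.

**Inside $S$.** The sets $B(v)$ and $D_{vw}$ are pairwise disjoint, all $\sigma_{vw}$ are nonnegative, and $\xi(v,S)\le2m\ell$. Hence
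$$\sum_{w\in T}\big(\sigma_{vw}+|D_{vw}\cap S|\big)\le|S|+2m\ell. \tag{5}$$

**Outside $S$.** Discard from $T$ the at most $2\ell$ vertices counted by $\iota(v,P)$. Their sets $D_{vw}$ have total size at most $2m\ell$. Split the rest into $T_0,\dots,T_{K-1}$, where $w\in T_j$ if $\lfloor d(v)/\ell\rfloor=j$ just before $vw$ was claimed. Then $|T_j|\le\ell$. For $w\in T_j$ we have
$$D_{vw}\subseteq N_{vw}\cap F_j(v),\qquad\operatorname{err}_P(N_{vw},F_j(v))\le3\ell .$$

Below, $j$ ranges over the indices with $T_j\ne\varnothing$, and $A$ ranges over the parts of $P$ outside $S$. Put
$$x_{j,A}=\sum_{w\in T_j}\pi_A(N_{vw}),\qquad
g_{j,A}=\min\Big\{\sum_{w\in T_j}|D_{vw}\cap A|,\ x_{j,A}|F_j(v)\cap A|\Big\}.$$
Then $0\le x_{j,A}\le C/K<1$. By the definition of $\operatorname{err}_P$, and since $|T|\le m$,
$$\sum_{w\in T}|D_{vw}\setminus S|\le\sum_{j,A}g_{j,A}+5m\ell. \tag{6}$$

The sets $D_{vw}$ with $w\in T_i$ and $i<j$ are pairwise disjoint and disjoint from $F_j(v)$. Therefore
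$$g_{j,A}\le x_{j,A}\Big(|A|-\sum_{i<j}g_{i,A}\Big).$$
Writing $x_A=\sum_jx_{j,A}$, we obtain
$$|A|-\sum_jg_{j,A}\ge|A|\prod_j(1-x_{j,A})\ge|A|\Big(e^{-x_A}-\frac CKx_A\Big).$$
The last step uses $0\le e^{-x}-(1-x)\le x^2$ and the fact that all factors lie in $[0,1]$.

Let $\psi(x)=xe^{-Zm^2/x}$ for $x>0$, and $\psi(0)=0$. We have $\sum_A|A|=n'$ and $\sum_A|A|x_A\le Zm^2\le m^2$. By Jensen's inequality, $\sum_A|A|e^{-x_A}\ge\psi(n')$. Thus
$$\sum_{j,A}g_{j,A}\le n'-\psi(n')+Cm\ell. \tag{7}$$

**Conclusion.** By (2) and (5)–(7),
$$Ym^2\le n-\psi(n')+(C+7)m\ell .$$
Since $0\le\psi'\le1$, inequality (4) gives $\psi(n')\ge m^2Ge^{-Z/G}-3m\ell$. By (1),
$$Y+Ge^{-Z/G}\le\tfrac12-\varepsilon+\frac{C+10}K\le\tfrac12 .\qquad∎$$

## 7. An analytic lemma

This section does not refer to the game. Put
$$k(x)=\tfrac43(1-x^2).$$
On $[0,\frac12]$ this function decreases from $\frac43$ to $1$.

**Lemma 8.** *Let $0<y\le\frac12$, and let $I\subseteq[0,y]$ be a finite union of intervals of total length $\lambda>0$. Let $b,z$ be step functions on $I$ with*
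$$0\le b(x)\le x,\qquad0\le z(x)\le1-k(x)b(x).$$
*Put $Y=\int_I(1-b)$ and $Z=\int_Iz$. Let $0\le r<1$ and $G=(1-r^2)/2$. If $Y+Ge^{-Z/G}\le\frac12$, then $r\ge k(y)\lambda$.*

*Proof.* Write $\kappa=k(y)$, $p=r^2/2$ and $\int_Ib=\beta\lambda$. Then
$$0\le\beta\le y-\lambda/2,\qquad Y=(1-\beta)\lambda\le\tfrac12 .$$

**Step 1: a gap between $Y$ and $Z$.** Extend $b$ by zero to $[0,y]$. We have $k(x)-\kappa=\frac43(y^2-x^2)\ge\frac83\int_x^yb$. Hence
$$Y-Z\ge\int_I(k(x)-1)b(x)\,dx\ge(\kappa-1)\beta\lambda+\tfrac43\beta^2\lambda^2=:Q .$$
The integral here is at most $\beta\lambda/3$, and $\beta\le\frac12$. So $0\le Q\le Y/3$.

**Step 2: removing the exponential.** We claim that
$$p\ge\tfrac{14}{15}Y^2+Q\big(1-\tfrac32Y\big). \tag{8}$$
The right side is at most $Y/2+Y/3$, so we may assume $a:=Y-p>0$.

The hypothesis says $a\le G(1-e^{-Z/G})$. So $a<G$ and $Z\ge-G\ln(1-a/G)$. Comparing power series gives
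$$-\ln(1-x)\ge x+\frac{x^2}{2-\frac43x}\qquad(0\le x<1).$$
Therefore
$$p-Q\ge Z-a\ge\frac{a^2}{2G-\frac43a}=\frac{(Y-p)^2}{1-\frac43Y-\frac23p}.$$
The denominator is positive. Clearing it and completing the square in $p$, we get
$$\begin{aligned}
p&\ge Y^2+Q-\tfrac43QY-\tfrac23p(Y+Q)+\tfrac53p^2\\
&\ge Y^2+Q-\tfrac43QY-\tfrac1{15}(Y+Q)^2\\
&=\tfrac{14}{15}Y^2+Q\big(1-\tfrac{22}{15}Y-\tfrac1{15}Q\big).
\end{aligned}$$
Since $Q\le Y/2$, this proves (8).

**Step 3: reduction to a polynomial.** Dividing (8) by $\lambda^2$ gives
$$\frac p{\lambda^2}\ge\tfrac{14}{15}(1-\beta)^2+\Big(\frac{(\kappa-1)\beta}\lambda+\tfrac43\beta^2\Big)\Big(1-\tfrac32(1-\beta)\lambda\Big).$$
For fixed $\beta$ and $\kappa$, expanding the product shows that the right side is nonincreasing in $\lambda>0$. So on the right we may replace $\lambda$ by its upper bound $2(y-\beta)$. Put
$$s=2y,\qquad t=1-\beta/y,\qquad\bar t=1-t,\qquad\varrho=t^2+\bar t^{\,2}.$$
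Then $s,t\in(0,1]$ and $\varrho\le1$. Also $\beta=s\bar t/2$, $2(y-\beta)=st$ and $\kappa=(4-s^2)/3$. Substituting gives $360\,t\,(p/\lambda^2-\kappa^2/2)\ge H(s)$, where
$$H(s)=84t(2-s\bar t)^2-20t(4-s^2)^2+15\bar t(1-\varrho s^2)(4-6st+3s^2t\bar t).$$
It remains to prove that $H(s)\ge0$.

**Step 4: positivity.** Write $H(s)=c_0+c_1s+c_2s^2+c_3s^3-c_4s^4$, and put $\omega=7t-2$. Expanding gives
$$c_0=60-44t,\qquad c_1=-426t\bar t,\qquad c_3=90t\bar t\varrho,\qquad c_4=20t+45t\bar t^{\,2}\varrho,$$
$$H(1)=6t\omega^2+6t^2+90t^4\bar t .$$
Every quartic written in this form satisfies
$$H(s)=c_0(1-s)^2+(2c_0+c_1)s(1-s)+H(1)s^2+s^2(1-s)\big((1+s)c_4-c_3\big).$$

By AM–GM, $c_4\ge t\varrho(20+45\bar t^{\,2})\ge60t\bar t\varrho=\frac23c_3$. Also $0\le c_3\le90/4$. Hence
$$s\big((1+s)c_4-c_3\big)\ge\tfrac13c_3\,s(2s-1)\ge-\tfrac1{24}c_3\ge-1 .$$
Moreover,
$$2c_0+c_1-1+\tfrac35c_0\omega=\tfrac15(235-1046t+1206t^2)>0,$$
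because $1046^2=1094116<1133640=4\cdot235\cdot1206$. Together these give
$$H(s)\ge c_0\Big((1-s)^2-\tfrac35\omega s(1-s)\Big)+H(1)s^2 .$$

If $\omega\le0$, we are done. If $\omega>0$, completing the square gives
$$H(s)\ge s^2\big(H(1)-0.09\,c_0\omega^2\big).$$
From $(7t-4)^2\ge0$ we get $t^2\ge\frac8{49}\omega\ge0.15\,\omega$. Thus $90t^4\ge2\omega^2$, and
$$6t^2\ge0.9\,\omega\ge0.9\,\omega^2(2-\omega)=0.9\,\omega^2(4-7t).$$
Therefore
$$\frac{H(1)}{\omega^2}\ge6t+0.9(4-7t)+2(1-t)=5.6-2.3t\ge5.4-3.96t=0.09\,c_0 .$$
So $H(s)\ge0$. Hence $p\ge\kappa^2\lambda^2/2$, which is the claim. ∎

## 8. Proof of Theorem 1

We prove a strengthening of $(\ast)$ by induction.

**Proposition 9.** *Just before each move of Maker, for every arc $(u,v)$ with $uv$ free and every integer $j$ with $0\le j\le m/2$,*
$$k(j/m)\,|N_j(v)\cap F(u)|\le m-d(u).$$

*Proof.* Assume the statement held before all earlier moves of Maker. Let $T=N_j(v)\cap F(u)$. If $T=\varnothing$, the claim follows from $d(u)<m$. If $d(u)=0$, it follows from $\frac43\cdot\frac m2\le m$. So assume $T\ne\varnothing$ and $d(u)>0$.

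Let $w_1,w_2,\dots$ be the Maker-neighbours of $v$ in order, and let $w_i\in T$. Just before Maker claimed $vw_i$, that edge was free and $v$ had degree $i-1\le m/2$. The induction hypothesis for the arc $(w_i,v)$ in that position gives
$$k\Big(\frac{i-1}m\Big)b_{vw_i}\le m-z_{vw_i}.$$
Also $b_{vw_i}\le i-1$.

Let $I$ be the union of the intervals $(\frac{i-1}m,\frac im]$ over all $w_i\in T$. On the $i$-th interval put $b=b_{vw_i}/m$ and $z=z_{vw_i}/m$. Since $k$ is decreasing, these functions satisfy the conditions of Lemma 8 with $y=j/m$ and $\lambda=|T|/m$.

The integrals $Y$ and $Z$ are exactly the sums in Lemma 7. That lemma supplies the remaining hypothesis, with $r=1-d(u)/m$. Lemma 8 now gives $k(j/m)|T|\le m-d(u)$. ∎

**Upper bound.** Consider a free edge $uv$ just before a move of Maker. Proposition 9 with $j=m/2$ is $(\ast)$, since $k(\frac12)=1$. Hence
$$|N(v)\cap F(u)|\le m-d(u)+\big(d(v)-\tfrac m2\big)_+ ,$$
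and the same holds with $u$ and $v$ exchanged.

If $d(v)\le m/2$, then $\tau(uv)\le(m-d(u))+d(u)=m$. The case $d(u)\le m/2$ is symmetric. If both degrees exceed $m/2$, then
$$\tau(uv)\le\big(\tfrac m2-d(u)+d(v)\big)+\big(\tfrac m2-d(v)+d(u)\big)=m .$$

So Maker never has a move with $\tau>m$, and the play is never stopped. Breaker claims every threat in the round in which it appears, so Maker never completes a triangle. Therefore
$$q_\triangle(n)\le m+3h=\Big(\frac{1+3\varepsilon}{\sqrt{1-2\varepsilon}}+o(1)\Big)\sqrt{2n}.$$
Since $\varepsilon>0$ can be taken arbitrarily small, $q_\triangle(n)\le(\sqrt2+o(1))\sqrt n$.

**Lower bound** (Chvátal and Erdős [4]). Maker claims edges at one fixed vertex for as long as possible, obtaining $d\ge1$ of them. She then completes a triangle unless Breaker owns the other $n-1-d$ edges at that vertex and all $\binom d2$ edges between her leaves. This requires $qd\ge n-1-d+\binom d2$, and so
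$$q\ge\frac{n-1}d+\frac d2-\frac32\ge\sqrt{2n-2}-\frac32 .$$
This completes the proof of Theorem 1. ∎
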